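\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\bq}{\mathbf q}
\newcommand{\bz}{\mathbf z}
\newcommand{\bn}{\mathbf n}
\newcommand{\ep}{\epsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Knotted singularities of $\Z/2$ harmonic forms]{Knots and links in the singularity models of $\Z/2$ harmonic forms and spinors}
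\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every link $L$, there are homogeneous $\Z/2$ harmonic functions, 1-forms and spinors on euclidean $\R^4$ whose branching set is the cone over a smooth link containing $L$ as a split sublink. In particular, every knot type occurs in a four-dimensional singularity model. The models come from two-valued eigenfunctions of high energy on the round 3-sphere, and $L$ appears at a scale much smaller than the wavelength.
\end{abstract}
\maketitle

\section{Introduction}

When a sequence of solutions to a gauge-theoretic equation in dimension three or four diverges, what survives after normalization is often a harmonic form or spinor that is defined only up to sign. The sign changes around a branching set of codimension two. As in the theory of minimal submanifolds, the singular points of this set are studied by rescaling, which produces homogeneous solutions on euclidean space \cite{T}. These are called singularity models. In dimension four the branching set of a model is a cone over a one-dimensional subset of $\Sp^3$, and a basic problem is to determine how this subset can be knotted.

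Models are hard to find. C.~H.~Taubes and Y.~Wu \cite{TW3} describe three sources of them on $\R^4$. One can pull back models on $\R^3$, such as those of \cite{TW1,CH1}. One can take half-integer powers of homogeneous polynomials on $\C^2$ \cite{T,HMT}. Finally, one can use the symmetries of regular polytopes \cite{TW3}; see also \cite{FMM}. In all three cases the branching set is a cone over arcs of great circles, and when these arcs form a smooth link, its components are unknotted.

To formulate the problem, let $\Sigma$ be a smooth link in $\Sp^3$ or $\R^3$, and let $r$ be the distance to $\Sigma$. Let $\cI_\Sigma$ be the flat real line bundle on the complement with holonomy $-1$ around every meridian. We call a section $u$ of $\cI_\Sigma$ \emph{nondegenerate} if
\begin{equation}\label{nondeg}
C^{-1}r^{1/2}\leq|\nabla u|\leq Cr^{1/2}\qquad\text{near }\Sigma .
\end{equation}
Suppose that a nondegenerate section on the round sphere satisfies
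\begin{equation}\label{eigen}
-\Delta_{\Sp^3}u=\nu(\nu+2)u,\qquad \nu>2 .
\end{equation}
Since $u$ has a zero on every meridian, $|u|\leq Cr^{3/2}$, and interior estimates give $|\nabla^2u|\leq Cr^{-1/2}$. The section $\hat u(x)=|x|^\nu u(x/|x|)$ is harmonic on the complement of the cone over $\Sigma$. The 1-form $d\hat u$ and its Clifford product with a constant spinor are harmonic as well. Their norms are locally H\"older continuous and vanish on the cone, and their first derivatives are locally square integrable. They are therefore singularity models in the sense of \cite[Definition 1.1]{TW3}.

For any $\Sigma$ the Laplacian on $\cI_\Sigma$ has infinitely many eigensections of finite energy, but their gradients generally blow up like $r^{-1/2}$. Removing this singularity is a nonlinear equation for $\Sigma$, of free boundary type. Our main result is that this equation puts no restriction on the sublinks of $\Sigma$.

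\begin{theorem}\label{T.main}
Let $L$ be a link. There is an integer $M$ such that, for every sufficiently large even integer $n$, equation \eqref{eigen} has a nondegenerate solution on the round $\Sp^3$, for some $\nu>n$, whose branching set is the split union of $2n^2$ copies of $L$, $2n^2$ copies of its mirror image, and $4n^2M$ unknots.

Consequently, every link is a split sublink of the link of a homogeneous $\Z/2$ harmonic $1$-form, and of a homogeneous $\Z/2$ harmonic spinor, on euclidean $\R^4$.
\end{theorem}

The proof transplants a solution from $\R^3$ to a very small ball of the sphere. Write $B_\varrho$ for the ball of radius $\varrho$ about the origin of $\R^3$. A \emph{euclidean model} is a triple $(\Sigma,U,P)$ consisting of a smooth link $\Sigma\subset B_1$, a nondegenerate harmonic section $U$ of $\cI_\Sigma$ on $\R^3\setminus\Sigma$, and a harmonic polynomial $P$ such that $U-P\to0$ at infinity. Here and below $\cI_\Sigma$ is trivialized outside $B_1$.

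\begin{theorem}\label{T.euclid}
Every link is isotopic to the branching set of a euclidean model.
\end{theorem}

Euclidean models branched along ellipses were found by S.~Donaldson \cite{D2} and D.~Yan \cite{Y1}. J.~Chen, S.~He and W.~A.~Salm \cite{CHS} realized every link in $\R^3$ after changing the metric on a compact set, and further constructions with a variable metric are given in \cite{CH2}. That freedom is not available for singularity models. We prove Theorem~\ref{T.euclid} by combining a local solution, a Runge theorem and a stability theorem, which is the scheme of A.~Enciso and D.~Peralta-Salas for level sets \cite{EP}.

The passage from euclidean solutions to eigenfunctions of high energy is known as inverse localization. It was carried out for the curl operator in \cite{EPT} and for the Dirac operator in \cite{TL}. In those linear problems the eigenspaces are large, and one may choose any element of them. Here a small branching set splits the eigenvalue, and so determines the eigenfunction, which must in turn determine the branching set. There is no continuous parameter left to adjust.

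We use discrete choices instead. After imposing a large reflection symmetry, the sphere looks like an infinite rectangular cylinder, along which spherical harmonics are quasiperiodic. By Kronecker's theorem a suitable harmonic nearly attains every small jet somewhere on the cylinder. At finitely many such places we insert small branching circles, as Yan does at zeros of harmonic 1-forms \cite{Y2}. We arrange that their effects balance and single out the chosen harmonic among all the others. The resulting solution is robust enough to tolerate one more, much smaller, euclidean model. Large symmetry groups and balancing conditions play a comparable role in doubling constructions for minimal surfaces \cite{KY}.

Section~\ref{S.main} states the inverse localization theorem and deduces Theorem~\ref{T.main}. Section~\ref{S.loc} proves inverse localization from three propositions, which are established in Sections~\ref{S.green}, \ref{S.jets} and \ref{S.stab}. Theorem~\ref{T.euclid} is proved in Section~\ref{S.euclid}, and Section~\ref{S.final} discusses what remains open.

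\section{Proof of the main theorem}\label{S.main}

Write the points of $\Sp^3\subset\C^2$ as $(e^{i\phi_1}\cos s,\,e^{i\phi_2}\sin s)$. The tetrahedron
\[
\Omega_n=\{0<s<\pi/2,\ 0<\phi_1,\phi_2<\pi/n\}
\]
is a fundamental domain for the group $\Gamma_n$, of order $4n^2$, generated by the reflections in its faces. Fix $s_0\in(0,\pi/2)$ with $\tan^2s_0$ irrational. On $\Omega_n$ we use the coordinates $x=(y,t)$ given by
\[
y=(n\phi_1\cos s_0,\ n\phi_2\sin s_0),\qquad t=n(s-s_0).
\]
Thus $y$ ranges over the fixed rectangle $D=(0,\pi\cos s_0)\times(0,\pi\sin s_0)$. The metrics $g_n=n^2g_{\Sp^3}$ converge smoothly on bounded sets to the euclidean metric of $D\times\R$.

\begin{theorem}\label{T.loc}
Let $(\Sigma_0,U_0,P_0)$ be a euclidean model. There is an integer $M$ with the following property. Given $\eta>0$, for every sufficiently large even $n$ there are a $\Gamma_n$-invariant smooth link $\Sigma\subset\Sp^3$ and a nondegenerate section $u$ of $\cI_\Sigma$ solving \eqref{eigen}, such that:
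\begin{enumerate}
\item $k<\nu<k+\eta$ for some integer $k\geq n$;
\item $\Sigma\cap\overline\Omega_n$ lies inside $M+1$ disjoint closed coordinate balls in $\Omega_n$, and meets each of the last $M$ balls in an unknot;
\item after a translation and dilation taking the first ball to $\overline B_2$, the part of $\Sigma$ in it is isotopic to $\Sigma_0$ and $\eta$-close to it in $C^1$, and a multiple of $u$ is uniformly $\eta$-close to $U_0$ on $B_2\setminus B_1$.
\end{enumerate}
\end{theorem}

To prove Theorem~\ref{T.main}, take a euclidean model with $\Sigma_0$ isotopic to $L$ from Theorem~\ref{T.euclid}, and apply Theorem~\ref{T.loc}. The images of the $M+1$ balls under $\Gamma_n$ are disjoint, so $\Sigma$ is the split union of the links that they contain. Half of the elements of $\Gamma_n$ preserve orientation and half reverse it, which gives the stated numbers of copies. The assertion about forms and spinors follows from the discussion after \eqref{eigen}.

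\section{Inverse localization with branching: proof of Theorem~\ref{T.loc}}\label{S.loc}

We first state the three ingredients of the proof. They concern the linear problem on $\Omega_n$, the jets of quasiperiodic waves, and the reaction of a euclidean model to an incident field.

For a pair of positive integers $\xi=(a,b)$, let $S_\xi(y)$ be the function $\sin(an\phi_1)\sin(bn\phi_2)$, normalized in $L^2(D)$. These functions of $y$ do not depend on $n$. They are the Dirichlet eigenfunctions of $D$, with eigenvalues $\Lambda_\xi=\Lambda_\xi(s_0)$, where
\[
\Lambda_\xi(s)=\frac{a^2}{\cos^2s}+\frac{b^2}{\sin^2s}.
\]
The $\Lambda_\xi$ are distinct by the choice of $s_0$. Given a large number $\rho$ with $\rho^2\neq\Lambda_\xi$ for all $\xi$, put
\[
\Xi=\{\xi:\Lambda_\xi<\rho^2\},\qquad \kappa_\xi=|\rho^2-\Lambda_\xi|^{1/2}.
\]
For amplitudes $h\in\R^\Xi$ and phases $\vt\in(\R/2\pi\Z)^\Xi$, the function
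\[
Y_{h,\vt}(y,t)=\sum_{\xi\in\Xi}h_\xi S_\xi(y)\cos(\kappa_\xi t+\vt_\xi)
\]
solves the Helmholtz equation $(\Delta+\rho^2)Y=0$.

For even $n$ choose an even integer $k=k_n$ with $k/n\to\rho$, and write $\nu=k+\sigma$. In the coordinates $x$, the operator
\[
\cL_{n,\sigma}=\sqrt{\det g_n}\,\big(\Delta_{g_n}+n^{-2}\nu(\nu+2)\big)
\]
has divergence form. Its coefficients converge smoothly on bounded sets to those of $\cL_{\infty,\sigma}:=\Delta+\rho^2$. For $0<\sigma<1$, let $G_{n,\sigma}$ be the inverse of $-\cL_{n,\sigma}$ with Dirichlet conditions on $\Omega_n$. Equivalently, one extends the source by odd reflection and solves on $\Sp^3$.

\begin{proposition}\label{P.green}
Every sequence of even integers $n\to\infty$ has a subsequence for which the following holds. There are phases $\theta$, an inner product on $\R^\Xi$ and a number $\sigma_0\in(0,1)$ such that, writing $Y_h=Y_{h,\theta}$ and defining $\Pi q\in\R^\Xi$ by $\langle\Pi q,h\rangle=\int qY_h$, we have
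\begin{equation}\label{pole}
G_{n,\sigma}q\longrightarrow-\sigma^{-1}Y_{\Pi q}+R_\sigma q .
\end{equation}
The convergence is in operator norm on $L^2(K)$, for each bounded $K\subset D\times\R$, locally uniformly in $\sigma\in(0,\sigma_0]$. The operator $R_\sigma$ is a right inverse of $-(\Delta+\rho^2)$, depends smoothly on $\sigma\in[-\sigma_0,\sigma_0]$, and has these properties.
\begin{enumerate}
\item For compact $D'\subset D$, its kernel satisfies
\[
\Big|R_\sigma(x,x')-\frac1{4\pi|x-x'|}\Big|+|\partial_\sigma R_\sigma(x,x')|\leq C\qquad (x,x'\in D'\times\R).
\]
\item If $q$ has compact support, then as $t\to+\infty$ the function $R_\sigma q$ differs by an exponentially decaying term from some $Y_{h,\vt}$ with $|h|\leq C\|q\|_{L^1}$.
\end{enumerate}
\end{proposition}

Fix an integer $d\geq2$ with $d>\deg P_0$. Let $\cH_d$ be the space of harmonic polynomials of degree at most $d$ in $X\in\R^3$. For a function $\psi$ defined near $p$, let $J_p\psi$ be the unique element of $\cH_d$ whose derivatives $\partial_y^\beta\partial_t^i$ at $0$ agree with those of $\psi$ at $p$ whenever $i\leq1$ and $|\beta|+i\leq d$.

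We will use the following observation. Suppose that the functions $\psi_\ep$ solve the Helmholtz equation and are uniformly bounded on balls of fixed radius about points $p_\ep$. If $e\leq d$, then as $\ep\to0$,
\begin{equation}\label{blowup}
\ep^{-e}(J_{p_\ep}\psi_\ep)(\ep X)\to P\quad\Longrightarrow\quad \ep^{-e}\psi_\ep(p_\ep+\ep X)\to P\ \text{ in }C^1_{\rm loc}.
\end{equation}
Indeed, the derivatives of order $d+1$ of the rescaled functions are $O(\ep)$. The lower Taylor coefficients with at most one $t$-derivative converge by hypothesis. The remaining ones then converge by the rescaled equation $\partial_t^2=-\Delta_y-\ep^2\rho^2$.

Write $J(h,y,\vt)=J_{(y,0)}Y_{h,\vt}$. For a unit vector $\bn$, put $Q_\bn(X)=3(\bn\cdot X)^2-|X|^2$.

\begin{proposition}\label{P.jets}
There are $\rho>2$ as above, with $(\kappa_\xi)_{\xi\in\Xi}$ rationally independent, and $c\in(0,\infty)^\Xi$, such that the following hold.
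\begin{enumerate}
\item For some $y_0\in D$, a fixed neighborhood of $0$ in $\cH_d$ lies in the image of $J(c',y_0,\cdot)$ for all $c'$ near $c$.
\item There are pairs $(y_j,\vt_j)$, $1\leq j\leq M$, at which $\partial_\vt J(c,\cdot,\cdot)$ is surjective and
\[
J(c,y_j,\vt_j)=\gamma_jQ_{\bn_j}+O(|X|^3),\qquad\gamma_j>0 .
\]
The linear forms $e_j(h)=Y_{h,\vt_j}(y_j,0)$ have common kernel $\R c$, and $\sum m_je_j=0$ for some numbers $m_j>0$.
\end{enumerate}
\end{proposition}

Let $\mathcal O$ be the affine Banach space of operators $\cL=\dv(\mathsf A\nabla\,\cdot\,)+V$ on $\R^3$, where $\mathsf A$ is symmetric and $\mathsf A-I$, $V$ are of class $C^3$ and supported in $\overline B_4$. For $\cL$ near $\Delta$, let $G_\cL q$ be the single-valued solution of $-\cL\psi=q$ that decays at infinity.

\begin{proposition}\label{P.resp}
Let $(\Sigma,U,P)$ be a euclidean model. There is a $C^1$ map $\cQ$, from a neighborhood of $(P,\Delta)$ in $C^1(\overline B_2)\times\mathcal O$ to the continuous functions on $\R^3$ supported in $\overline B_2$, with these properties.
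\begin{enumerate}
\item Suppose that $\cL$ has smooth coefficients and that $f$ extends to a solution of $\cL f=0$ in $B_3$. Then there are a smooth link $\Sigma'\subset B_1$ and a nondegenerate section $u$ of $\cI_{\Sigma'}$ with
\[
\cL u=0\ \text{ in }B_3\setminus\Sigma',\qquad u=f+G_\cL\cQ(f,\cL)\ \text{ in }B_3\setminus B_2 .
\]
As $(f,\cL)\to(P,\Delta)$, we have $\Sigma'\to\Sigma$ in $C^1$ and $u\to U$ uniformly on $B_2\setminus B_1$.
\item $G_\Delta\cQ(P,\Delta)=U-P$ outside $B_2$.
\item The function $\tau\mapsto\int\cQ(P+\tau,\Delta)$ has negative derivative at $\tau=0$.
\end{enumerate}
\end{proposition}

We now prove Theorem~\ref{T.loc}. Fix the data of Proposition~\ref{P.jets}; this determines $M$. It suffices to obtain the conclusion for all large $n$ along each subsequence given by Proposition~\ref{P.green}, so we fix one.

\medskip\noindent\emph{Step 1: the circle.}
We need the rotationally symmetric member of the family in \cite{D2,Y1}. Introduce oblate spheroidal coordinates by
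\[
X_1^2+X_2^2=(1+\zeta_1^2)(1-\zeta_2^2),\qquad X_3=\zeta_1\zeta_2 ,
\]
with $\zeta_1\in\R$ and $|\zeta_2|\leq1$. Odd functions of $(\zeta_1,\zeta_2)$ are sections branched along the unit circle. On such functions the Laplacian is a multiple of $\partial_{\zeta_1}(1+\zeta_1^2)\partial_{\zeta_1}+\partial_{\zeta_2}(1-\zeta_2^2)\partial_{\zeta_2}$. Hence
\[
U_\circ=\frac2{3\pi}\Big((3\zeta_2^2-1)\big[(3\zeta_1^2+1)\arctan\zeta_1+3\zeta_1\big]+4\arctan\zeta_1\Big)
\]
is harmonic. Its Taylor series begins with $-\frac8{3\pi}\re(\zeta_1+i\zeta_2)^3$, and $(\zeta_1+i\zeta_2)^2=|X|^2-1+2iX_3$, so it is nondegenerate. On the sheet $\zeta_1>0$, with $Q=3X_3^2-|X|^2$,
\begin{equation}\label{circle}
U_\circ=Q+2-\frac8{3\pi|X|}+\frac{4Q}{15\pi|X|^5}+O(|X|^{-5}).
\end{equation}

Choose $\varrho_j\in(0,1)$ so that the numbers $\gamma_j\varrho_j^3$ are proportional to the $m_j$. Rotating $\gamma_j\varrho_j^2U_\circ(X/\varrho_j)$ gives a euclidean model with polynomial
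\[
P_j=\gamma_j(Q_{\bn_j}+2\varrho_j^2),\qquad 1\leq j\leq M .
\]
Let $\cQ_j$ be the map given by Proposition~\ref{P.resp} for this model, and let $\cQ_0$ be the one for $(\Sigma_0,U_0,P_0)$. Green's formula on a large sphere, Proposition~\ref{P.resp}(2) and \eqref{circle} give, for $j\geq1$,
\begin{equation}\label{moments}
\int\cQ_j(P_j,\Delta)=-\frac{32}3\gamma_j\varrho_j^3,\qquad \int\cQ_j(P_j,\Delta)P_j=-\frac{256}{15}\gamma_j^2\varrho_j^5 .
\end{equation}

\medskip\noindent\emph{Step 2: the matching equations.}
The $j$-th model will be placed at a point $p_j=(y_j,t_j)$, at scale $\ep_j$ and with amplitude $\alpha_j$, where
\[
(\ep_j,\alpha_j)=(\ep,\ep^2)\quad(j\geq1),\qquad(\ep_0,\alpha_0)=(\delta,\delta^d).
\]
The $t_j$ will be at least $1$ apart. We will choose $\ep$ small, then $\delta$ small, and then $n$ large.

Let $\cL_j\in\mathcal O$ be the operator $\ep_j^2\cL_{n,\sigma}$, written in the variable $X=(x-p_j)/\ep_j$, with its coefficients joined to those of $\Delta$ by a fixed cutoff in $B_4\setminus B_3$. We allow $n=\infty$. Set $R_{\infty,\sigma}=R_\sigma$, and $R_{n,\sigma}q=G_{n,\sigma}q+\sigma^{-1}Y_{\Pi q}$ for finite $n$.

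The unknowns are functions $f_j\in C^1(\overline B_2)$ near $P_j$, a vector $h\in c^\perp$, and the number $\sigma$. Put $q_j=\cQ_j(f_j,\cL_j)$ and
\[
\bq(x)=\sum_j\alpha_j\ep_j^{-2}q_j\Big(\frac{x-p_j}{\ep_j}\Big),\qquad \psi=Y_{c+\ep^2h}+R_{n,\sigma}\bq .
\]
The equations are
\begin{align}
f_j&=\alpha_j^{-1}\psi(p_j+\ep_j\,\cdot\,)-G_{\cL_j}q_j\qquad\text{on }\overline B_2,\label{match}\\
0&=\sigma(c+\ep^2h)+\Pi\bq .\label{balance}
\end{align}

Suppose that they hold with $n$ finite and $0<\sigma<1$. By \eqref{balance}, $\psi=G_{n,\sigma}\bq$. The right side of \eqref{match} therefore extends $f_j$ to a solution of $\cL_jf_j=0$ in $B_3$. Proposition~\ref{P.resp}(1) gives a nondegenerate solution $u_j$ such that $\alpha_ju_j=\psi(p_j+\ep_j\,\cdot\,)$ on $B_3\setminus B_2$. Replace $\psi$ by $\alpha_ju_j$ inside each of these balls, and extend by odd reflection. The result is a nondegenerate solution of \eqref{eigen} on $\Sp^3$. It has all the properties in Theorem~\ref{T.loc}, provided that $\sigma$ is small and each $(f_j,\cL_j)$ is close to $(P_j,\Delta)$.

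\medskip\noindent\emph{Step 3: circles on the cylinder.}
In this step $n=\infty$ and the index $j=0$ is omitted. By Proposition~\ref{P.jets}(2) there are phases $\vt_j(\ep)\to\vt_j$ with
\[
J(c,y_j,\vt_j(\ep))=J(c,y_j,\vt_j)+2\gamma_j\varrho_j^2\ep^2 .
\]
By Kronecker's theorem, every half-line of the flow $t\mapsto\theta+t\kappa$ is dense in the torus of phases. So we can choose $t_j$, at least $1$ apart, with $\theta+t_j\kappa$ within $\ep^3$ of $\vt_j(\ep)$. By \eqref{blowup}, as $\ep\to0$,
\begin{equation}\label{sites}
\ep^{-2}Y_c(p_j+\ep X)\to P_j,\qquad Y_h(p_j+\ep X)\to e_j(h)\qquad\text{in }C^1(\overline B_2).
\end{equation}

The function $\ep^{-2}(R_\sigma\bq)(p_j+\ep\,\cdot\,)-G_{\cL_j}q_j$ is linear in $(q_1,\dots,q_M)$ and is annihilated by $\cL_j$ in $B_3$. Since $\cL_j-\Delta=O(\ep^2)$, Proposition~\ref{P.green}(1) bounds it and its $\sigma$-derivative by $C\ep\sum\|q_i\|_\infty$ on $B_3$. Interior estimates give the same bound in $C^1(\overline B_2)$. The constant does not depend on the $t_i$.

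Put $\sigma=\ep^5\hat\sigma$. Pair \eqref{balance} with $h'\in c^\perp$ and divide by $\ep^3$; pair it also with $c$ and divide by $\ep^5$. The system becomes an equation $F_\ep(\bz)=0$ for $\bz=(f_1,\dots,f_M,h,\hat\sigma)$. By \eqref{sites} and the preceding bound, its limit $F_0(\bz)=0$ reads
\begin{gather*}
f_j=P_j+e_j(h),\qquad \sum_je_j(h')\int\cQ_j(f_j,\Delta)=0\quad(h'\in c^\perp),\\
\hat\sigma\langle c,c\rangle+\sum_j\int\cQ_j(f_j,\Delta)P_j=0 .
\end{gather*}
Moreover, $F_\ep(\bz)$ and $DF_\ep(\bz)$ are jointly continuous in $(\bz,\ep)$ at points with $\ep=0$.

By \eqref{moments} and $\sum m_je_j=0$, the limit system has a solution $\bz_0$ with $f_j=P_j$, $h=0$ and $\hat\sigma>0$. Linearize at $\bz_0$ and eliminate the $f_j$. The equation for $h$ is then given by the bilinear form
\[
\sum_j e_j(h)\,e_j(h')\,\frac d{d\tau}\Big|_{\tau=0}\int\cQ_j(P_j+\tau,\Delta).
\]
This form is negative definite on $c^\perp$, by Propositions~\ref{P.resp}(3) and \ref{P.jets}(2). The last equation determines $\hat\sigma$. Thus $DF_0(\bz_0)$ is invertible. By the contraction principle, for small $\ep$ the map $F_\ep$ has a zero $\bz_*$ at which its derivative is invertible, and $\bz_*\to\bz_0$ as $\ep\to0$.

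Let $\psi_*$ and $\sigma_*>0$ be the corresponding function and parameter. We have $\|\bq\|_{L^1}=O(\ep^3)$. By Proposition~\ref{P.green}(2), $\psi_*$ is exponentially asymptotic as $t\to+\infty$ to some $Y_{c',\theta'}$ with $c'=c+O(\ep^2)$. Fix $\ep$ so small that Proposition~\ref{P.jets}(1) applies to $c'$, that $\sigma_*<\min(\eta,\sigma_0)$, and that the $(f_j,\cL_j)$ are as close to $(P_j,\Delta)$ as Step~2 requires. From now on constants may depend on $\ep$, and we write $F=F_\ep$.

\medskip\noindent\emph{Step 4: inserting the model and returning to the sphere.}
Since $d>\deg P_0$, the polynomial $\delta^dP_0(\cdot/\delta)$ tends to $0$ with $\delta$. For small $\delta$ it is therefore a value of $J(c',y_0,\cdot)$. Using Kronecker's theorem again, choose $t_0>1+\max_{j\geq1}t_j$ such that $J_{p_0}\psi_*$ is within $\delta^{d+1}$ of this polynomial. Then \eqref{blowup} gives
\begin{equation}\label{site0}
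\delta^{-d}\psi_*(p_0+\delta X)\to P_0\quad\text{in }C^1(\overline B_2)\text{ as }\delta\to0 .
\end{equation}

Now include the index $j=0$. With the normalizations of Step~3, write the system as
\[
F_{\delta,n}(\bz,f_0)=0,\qquad f_0=H_{\delta,n}(\bz,f_0),
\]
where the second equation is \eqref{match} for $j=0$. For a small fixed $\eta'>0$, consider the closed convex set
\[
\mathcal B=\{\|\bz-\bz_*\|\leq\delta^{d+1/2},\ \|f_0-P_0\|_{C^1}\leq\eta'\}.
\]
On $\mathcal B$ the new source has $L^1$ norm $O(\delta^{d+1})$. Proposition~\ref{P.green}(1) and interior estimates give, uniformly on $\mathcal B$ and in $t_0$,
\begin{align*}
F_{\delta,\infty}(\bz,f_0)&=F(\bz)+O(\delta^{d+1}),\\
H_{\delta,\infty}(\bz,f_0)&=\delta^{-d}\psi_*(p_0+\delta\,\cdot\,)+O(\delta^{-d}\|\bz-\bz_*\|)+O(\delta).
\end{align*}
The last term is the contribution of $q_0$, estimated as in Step~3. Define
\[
\mathcal T_n(\bz,f_0)=\big(\bz-DF(\bz_*)^{-1}F_{\delta,n}(\bz,f_0),\ H_{\delta,n}(\bz,f_0)\big).
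\]
By \eqref{site0} and the differentiability of $F$, on $\mathcal B$ we have
\[
\mathcal T_\infty=\big(\bz_*+o(\delta^{d+1/2}),\ P_0+o(1)\big).
\]
Fix a small $\delta$ for which $\mathcal T_\infty$ maps $\mathcal B$ into the concentric set with half the radii.

All the points and scales are now fixed, and $\sigma$ stays in a compact subset of $(0,\sigma_0)$. For finite $n$, the right side of \eqref{match} is the sum of a rescaled function $Y_{h''}$ and a solution of $\cL_jf=0$ in $B_3$. By \eqref{pole}, both terms converge in $L^2(B_3)$ as $n\to\infty$, uniformly on $\mathcal B$. By interior estimates they are bounded in $C^2(\overline B_2)$, and so they converge in $C^1(\overline B_2)$. Hence $\mathcal T_n\to\mathcal T_\infty$ uniformly, and $\mathcal T_n(\mathcal B)\subset\mathcal B$ for large $n$.

The same $C^2$ bounds show that $H_{\delta,n}$ and $F_{\delta,n}-\bz$ are compact maps, and that $DF(\bz_*)-I$ is a compact operator. Here the finite-dimensional components of $F$ are regarded as elements of $c^\perp\times\R$. It follows that $\mathcal T_n$ is continuous and compact. Schauder's theorem gives a fixed point, which solves \eqref{match} and \eqref{balance}. By Step~2, this proves Theorem~\ref{T.loc}.

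\section{The resolvent of a thin tetrahedron: proof of Proposition~\ref{P.green}}\label{S.green}

The operator $G_{n,\sigma}$ preserves the decomposition into the modes $S_\xi$. We treat the modes in $\Xi$ one at a time, and all the others together.

A function $f(s)S_\xi(y)$ is annihilated by $\cL_{n,\sigma}$ exactly when $v=\sqrt{\sin2s}\,f$ solves
\[
v''+n^2W_{n,\sigma}v=0,\qquad W_{n,\sigma}(s)=\frac{(k+\sigma+1)^2}{n^2}-\Lambda_\xi(s)+\frac1{n^2\sin^22s}.
\]
Let $\xi=(a,b)\in\Xi$. The limit $W=\rho^2-\Lambda_\xi(s)$ is strictly concave and has two simple zeros $s_-<s_0<s_+$. Let $v_-$ and $v_+$ be the solutions that are regular at $s=0$ and at $s=\pi/2$, respectively. For large $n$ we have $W_{n,\sigma}<0$ on $(0,s_-/2]$, so $v_-v_-'>0$ there.

We use the classical connection formula at a simple turning point \cite[Chapter 11]{O}, in the following form. Suppose that $W_n\to W$ smoothly on $[s',s'']$, that $W(s')<0$, and that $W$ has exactly one zero $s_-$ in this interval, which is simple. If a nonzero real solution of $v''+n^2W_nv=0$ has $vv'\geq0$ at $s'$, then a multiple of it equals
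\[
W^{-1/4}\cos\Big(n\int_{s_{-,n}}^s\sqrt{W_n}-\frac\pi4\Big)+o(1)
\]
uniformly on compact subsets of $(s_-,s'']$. Here $s_{-,n}$ is the zero of $W_n$.

Apply this to $v_-$, and let $\Theta_n(\sigma)$ be the phase at $s=s_0$. Uniformly for $0\leq\sigma\leq1$,
\[
\Theta_n'(\sigma)=\frac{k+\sigma+1}n\int_{s_{-,n}}^{s_0}W_{n,\sigma}^{-1/2}\ \longrightarrow\ \tau_\xi^-:=\rho\int_{s_-}^{s_0}W^{-1/2}\in(0,\infty).
\]
Define $\tau_\xi^+$ in the same way on $(s_0,s_+)$, and put $\tau_\xi=\tau_\xi^-+\tau_\xi^+$. Pass to a subsequence along which $\Theta_n(0)\to\theta_\xi$ modulo $2\pi$, for every $\xi\in\Xi$.

Since $a+b\leq\Lambda_\xi^{1/2}<\rho$, the integer $k-n(a+b)$ is positive for large $n$, and it is even. So there is a spherical harmonic of degree $k$ of the form $f(s)S_\xi(y)$. In other words, $v_-$ and $v_+$ are proportional when $\sigma=0$. After normalization we therefore have
\[
v_-\to\cos(\kappa_\xi t+\theta_\xi+\sigma\tau_\xi^-),\qquad v_+\to\cos(\kappa_\xi t+\theta_\xi-\sigma\tau_\xi^+),
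\]
locally uniformly in $t$ and uniformly in $\sigma$. By the differential equation, the $t$-derivatives converge too. Choose $\sigma_0<1$ with $\sigma_0\tau_\xi<\pi$ for all $\xi\in\Xi$. For $0<\sigma\leq\sigma_0$, the Green's function of the mode converges to
\begin{equation}\label{gxi}
g_\xi(t,t')=-\frac{\cos(\kappa_\xi t_<+\theta_\xi+\sigma\tau_\xi^-)\cos(\kappa_\xi t_>+\theta_\xi-\sigma\tau_\xi^+)}{\kappa_\xi\sin(\sigma\tau_\xi)},
\end{equation}
where $t_<=\min(t,t')$ and $t_>=\max(t,t')$.

Next let $q$ be supported in a fixed bounded set, and let $\psi$ be the sum of the components of $G_{n,\sigma}q$ with $\xi\notin\Xi$. Keep $\sigma$ in a compact subset of $(0,1)$. The spectrum of the sphere gives $\|\psi\|_{L^2(g_n)}\leq Cn\|q\|_{L^2}$.

Let $\mathcal E$ be the quadratic form of $-\cL_{n,\sigma}$. If $c_0$ is small, then $\Lambda_\xi(s)-\rho^2$ has a positive lower bound for $\xi\notin\Xi$ and $|s-s_0|\leq c_0$. Hence $\mathcal E\geq c_1\|\cdot\|_{L^2}^2$ on functions with no modes in $\Xi$ and with support in $|t|\leq c_0n$. Take $\zeta(t)=(e^{-c_2|t|}-e^{-c_2c_0n})_+$. Then
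\[
\mathcal E(\zeta\psi)=\int\zeta^2\psi q+\int\sqrt{\det g_n}\,(\zeta')^2\psi^2,\qquad|\zeta'|\leq c_2(\zeta+e^{-c_2c_0n}).
\]
For small $c_2>0$ it follows that
\[
\|\zeta\psi\|_{L^2}\leq C(1+ne^{-c_2c_0n})\|q\|_{L^2}\leq C\|q\|_{L^2}.
\]
We may assume that $c_2<\kappa_\xi$ for all $\xi\notin\Xi$.

Suppose that $q_n\rightharpoonup q$ and $\sigma_n\to\sigma$. By the energy estimate and Rellich's theorem, the corresponding functions $\psi_n$ are precompact in $L^2$ on bounded sets. Any limit solves the limiting equation and lies in $e^{c_2|t|}L^2$. Its modes are therefore given by the decaying kernels
\[
g_\xi(t,t')=e^{-\kappa_\xi|t-t'|}/(2\kappa_\xi),\qquad\xi\notin\Xi .
\]
The sequences were arbitrary. So $G_{n,\sigma}$ converges, in the stated sense, to the operator with kernel $\sum_\xi g_\xi(t,t')S_\xi(y)S_\xi(y')$.

Set $\langle h,h'\rangle=\sum_\Xi\kappa_\xi\tau_\xi h_\xi h'_\xi$. By \eqref{gxi}, the polar part of the limit at $\sigma=0$ is $-\sigma^{-1}Y_{\Pi q}$. Let $R_\sigma$ be the remainder. The modes in $\Xi$ contribute to $R_\sigma$ a kernel that is smooth in $\sigma$ and bounded, together with its $\sigma$-derivatives. The other modes contribute a kernel that is independent of $\sigma$, invariant under translation in $t$, and exponentially decaying for $|t-t'|\geq1$. This gives (2), and it gives (1) away from the diagonal. Finally,
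\[
R_\sigma(x,x')-\frac{\cos(\rho|x-x'|)}{4\pi|x-x'|}
\]
solves the Helmholtz equation in each variable, so it is locally bounded. By the translation invariance just noted, the bound is uniform along the cylinder. This proves (1).

\section{Jets and balancing: proof of Proposition~\ref{P.jets}}\label{S.jets}

Choose $y_0\in D$ at which no $S_\xi$ vanishes. The $d$-jets of the $S_\xi$ at $y_0$ span the space of all $d$-jets, even after finitely many $\xi$ are discarded. Otherwise a nonzero distribution supported at $y_0$ would have a finite sine series, and would be smooth.

Let $N=\dim\cH_d$ and $\xi_*=(4,4)$. We can thus find disjoint finite sets $E_0,\dots,E_N$ of modes, none containing $\xi_*$, each of which spans the $d$-jets. Choose an open interval of values $\rho>2$ on which $\Xi$ is constant and contains all the $E_i$ and all pairs with $a,b\leq4$. The functions $(\rho^2-\Lambda_\xi)^{1/2}$ have distinct branch points, so they are linearly independent. Each nontrivial rational combination of them has only isolated zeros. We fix $\rho$ outside this countable set.

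The jet $J(h,y_0,\vt)$ is a real-linear function $\mathcal J(\omega)$ of the vector $\omega_\xi=h_\xi e^{i\vt_\xi}$. Indeed, the Cauchy data of $Y_{h,\vt}$ on $t=0$ are
\[
\sum\re\omega_\xi\,S_\xi,\qquad-\sum\kappa_\xi\im\omega_\xi\,S_\xi .
\]
In particular $\mathcal J$ maps each $\C^{E_l}$ onto $\cH_d$. Write $\mathbf e_\xi$ for the standard basis of $\C^\Xi$. For $l=1,\dots,N$, choose successively $\xi^l\in E_l$ and a nonreal number $\omega_{\xi^l}$ so that the vectors $\mathcal J(i\omega_{\xi^l}\mathbf e_{\xi^l})$ form a basis of $\cH_d$. These vectors are the derivatives of $J$ with respect to the phases $\vt_{\xi^l}$.

Put $\omega_{\xi_*}=1$, and give the value $i$ to the other coordinates outside $E_0$. Choose the coordinates in $E_0$ so that $\mathcal J(\omega)=0$. Perturb them slightly to make them nonreal, and restore $\mathcal J(\omega)=0$ by adjusting the phases $\vt_{\xi^l}$. Write the result as $\omega_\xi=c_\xi e^{i\vt_\xi}$ with $c_\xi>0$. The implicit function theorem now gives (1). It also gives, for every $y$ near $y_0$, phases $\vt=\vt(y)$ such that
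\begin{equation}\label{zerojet}
J(c,y,\vt)=0,\quad\partial_\vt J\text{ is onto},\quad\vt_{\xi_*}=0,\quad\sin\vt_\xi\neq0\ \text{ for }\xi\neq\xi_* .
\end{equation}

Call a pair $(y,\vt')$ \emph{admissible} if $\partial_\vt J(c,y,\vt')$ is onto and $J(c,y,\vt')=\gamma Q_\bn+O(|X|^3)$ for some $\bn$ and some $\gamma>0$.

\begin{lemma}\label{L.cone}
If $Y_{h,\vt'}(y,0)\geq0$ for every admissible pair, then $h\in\R c$.
\end{lemma}

\begin{proof}
Fix $y$ near $y_0$, and let $\vt$ be as in \eqref{zerojet}. Put $e(\vt')=Y_{h,\vt'}(y,0)$, and let $K(\vt')\in\cH_2$ be the part of $J(c,y,\vt')$ of degree at most two. Both $e$ and $J$ change sign when $\pi$ is added to all the phases. Near $\vt$, and near its shift by $\pi$, the map $K$ is a submersion. So every zero of $K$ there is a limit of admissible phases, and $e\geq0$ at such zeros. By the sign change, $e$ vanishes on $K^{-1}(0)$ near $\vt$.

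It follows that $de=\ell\circ dK$ at $\vt$, for a linear form $\ell$ on $\cH_2$. Following a curve on which $K=\gamma Q_\bn$ with $\gamma\geq0$, we get $\ell(Q_\bn)\geq0$ for every $\bn$. The $Q_\bn$ sum to zero over any orthonormal frame, and they span the harmonic quadratic forms. Hence $\ell$ vanishes on these forms, and depends only on the value and the gradient at $0$. The $\vt_\xi$-component of $de=\ell\circ dK$ therefore reads
\[
h_\xi S_\xi\sin\vt_\xi=c_\xi(\ell_0S_\xi+\ell_1\partial_1S_\xi+\ell_2\partial_2S_\xi)\sin\vt_\xi+c_\xi\ell_3\kappa_\xi S_\xi\cos\vt_\xi ,
\]
with $\ell_0,\dots,\ell_3$ depending on $y$ but not on $\xi$. Taking $\xi=\xi_*$ gives $\ell_3=0$. Write $y=(\varphi_1\cos s_0,\varphi_2\sin s_0)$. After rescaling $\ell_1$ and $\ell_2$, we find for $\xi=(a,b)\neq\xi_*$ that
\[
\hat h_{ab}:=h_\xi/c_\xi=\ell_0+\ell_1\,a\cot(a\varphi_1)+\ell_2\,b\cot(b\varphi_2).
\]
With $T=\tan\varphi_1$, this gives
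\[
\hat h_{21}-\hat h_{11}=-\ell_1T,\qquad\hat h_{31}-\hat h_{11}=-\frac{8\ell_1T}{3-T^2}.
\]
The left sides do not depend on $y$, while $T$ ranges over an interval. Thus $\ell_1=0$, and in the same way $\ell_2=0$. So $h-\ell_0c$ is supported on $\xi_*$. Its last component vanishes too, because $e(\vt)=0=Y_{c,\vt}(y,0)$ and $S_{\xi_*}(y)\cos\vt_{\xi_*}\neq0$.
\end{proof}

The forms $h\mapsto Y_{h,\vt'}(y,0)$ of admissible pairs vanish on $c$. By Lemma~\ref{L.cone}, the convex cone that they generate in $(\R^\Xi/\R c)^*$ lies in no closed half-space, so it is the whole space. Choose a basis among these forms, and write the negative of its sum as a positive combination of further such forms. The resulting finite family satisfies (2).

\section{Stability of branching sets: proof of Proposition~\ref{P.resp}}\label{S.stab}

Donaldson \cite{D1} proved, by the Nash--Moser method, that nondegenerate $\Z/2$ harmonic 1-forms on closed manifolds persist under perturbation. A proof by the Banach implicit function theorem appears in \cite{B}. We need a version with sources, and we prove it directly in H\"older spaces.

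Let $\Sigma\subset B_1$ be a smooth link. In this section and the next, $s$ is arclength on $\Sigma$. An orthonormal normal frame gives tubular coordinates $(s,z)$, with $z\in\C$ and $r=|z|$. Twisting the frame if necessary, we may assume that $z^{1/2}$ is a section of $\cI_\Sigma\otimes\C$. The derivative of $z$ in the direction orthogonal to the normal discs is $z$ times a smooth function. Hence $\nabla z\cdot\nabla z$ is $z^2$ times a smooth function, and
\begin{equation}\label{lapz}
\Delta(z^\beta\eta)=z^{\beta-1}\big(z\Delta\eta+2\beta\,\nabla z\cdot\nabla\eta+m_\beta\eta\big)
\end{equation}
with $m_\beta$ smooth. On $\Sigma$ the bracket equals $4\beta\,\partial_{\bar z}\eta+m_\beta\eta$.

The holonomy on meridians gives Hardy's inequality $\int r^{-2}w^2\leq C\int|\nabla w|^2$ on coordinate balls centered on $\Sigma$. In particular, sections vanishing near $\Sigma$ are dense in $H^1$, and integration by parts for $H^1$ sections produces no terms on $\Sigma$.

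For $j=0,1$, let $\cS^j$ be the space of sections over $\overline B_5$ that are of class $C^{j,1/2}$ away from $\Sigma$ and have the form $\re(z^{1/2}\eta)$ in a fixed tube, with $\eta\in C^{j,1/2}$ complex valued. We give it the quotient norm, and use the same notation for vector fields. Let $\cX$ consist of the sections in $\cS^1$ that are harmonic outside $\overline B_4$ and decay at infinity. Let $\cY$ consist of the distributions $\dv F+f$ on $B_5\setminus\Sigma$, with $F\in\cS^0$ and $f\in L^\infty$, that vanish outside $\overline B_4$. It too carries the quotient norm. Each element of $\cY$ is the Laplacian of a unique decaying section of finite energy, by the Lax--Milgram theorem.

The next lemma is an analog of the estimates in slit domains of D.~De~Silva and O.~Savin \cite{DS}. We prove it by Campanato's method.

\begin{lemma}\label{L.linear}
If $w$ is of class $H^1$ near $\Sigma$ and $\Delta w=\dv F+f$ with $F\in\cS^0$ and $f\in L^\infty$, then $w$ is of class $\cS^1$ near $\Sigma$. The map $\Delta^{-1}:\cY\to\cX$ is bounded.
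\end{lemma}

\begin{proof}
Normalize so that the norms of $w$, $F$ and $f$ are at most one. Center the coordinates $x=(s,z)$ at a point $p\in\Sigma$. In this proof balls and affine functions refer to these coordinates, and $\|\cdot\|_\varrho$ is the root mean square over the ball of radius $\varrho$.

Write $F=\re(z^{1/2}X)$. The term $\dv\re(z^{1/2}X(p))$ has the form $\re(z^{-1/2}m)$ with $m$ smooth. By \eqref{lapz}, we can cancel $m(p)$ by subtracting $\re(az^{1/2}\bar z)$ from $w$, for a bounded constant $a$. The difference $w'$ satisfies
\[
\Delta w'=\dv F'+f',\qquad F'=\re\big(z^{1/2}(X-X(p))\big),
\]
with $|F'|\leq C|x|$ and $|f'|\leq C(1+|x|r^{-1/2})$. Consider the sections
\[
w_{\mathbf a}=\re\Big(z^{1/2}\big[a_0\big(1-\tfrac12m_{1/2}(p)\bar z\big)+a_1s+a_2z\big]\Big),\qquad\mathbf a\in\C^3 .
\]
By \eqref{lapz}, they satisfy $|\Delta w_{\mathbf a}|\leq C|\mathbf a||x|r^{-1/2}$.

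Let $E=\|\nabla(w'-w_{\mathbf a})\|_\varrho$. Let $H$ be the harmonic replacement of $w'-w_{\mathbf a}$ in the ball of radius $\varrho$, for the product metric $ds^2+|dz|^2$. The two metrics differ by $O(r)$, so the energy estimate and Hardy's inequality give
\[
\|\nabla(w'-w_{\mathbf a}-H)\|_\varrho\leq C(\varrho E+\varrho+\varrho^{3/2}|\mathbf a|).
\]
By separation of variables, $H$ is an orthogonal sum of homogeneous harmonic sections of degrees $\frac12,\frac32,\frac52,\dots$. The part of degree at most $\frac32$ is $\re(z^{1/2}(b_0+b_1s+b_2z))$, where
\[
|b_0|\leq C\varrho^{1/2}E,\qquad |b_1|+|b_2|\leq C\varrho^{-1/2}E .
\]
Its gradient differs from that of $w_{\mathbf b}$ by $O(\varrho E)$. On the ball of radius $\varrho/16$, the gradient of the rest of $H$ has root mean square at most $16^{-3/2}(1+C\varrho)E$.

Iterate with $\varrho_i=16^{-i}\varrho_0$, starting from $\mathbf a^0=0$ and replacing $\mathbf a$ by $\mathbf a+\mathbf b$ at each step. The numbers $\hat E_i=E_i/\varrho_i$ satisfy
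\[
\hat E_{i+1}\leq(\tfrac14+C\varrho_0)\hat E_i+C(1+\varrho_i^{1/2}|\mathbf a^i|),\qquad|\mathbf a^{i+1}-\mathbf a^i|\leq C\varrho_i^{1/2}\hat E_i .
\]
If $\varrho_0$ is small, induction shows that the $\hat E_i$ are bounded.

For complex affine functions $\ell$, the quantity $\|\nabla\re(z^{1/2}\ell)\|_\varrho$ is comparable to $\varrho^{-1/2}\sup_{|x|\leq\varrho}|\ell|$. This follows by scaling, because $\ell\mapsto\re(z^{1/2}\ell)$ is injective. Summing the increments, we obtain a bounded affine function $\ell_p$ with
\begin{equation}\label{camp}
\|\nabla(w-\re(z^{1/2}\ell_p))\|_\varrho\leq C\varrho\qquad(\varrho\leq\varrho_0).
\end{equation}
Compare \eqref{camp} at two points $p,p'$ at distance $\varrho$. The same equivalence of norms gives $|\ell_p-\ell_{p'}|\leq C\varrho^{3/2}$ on the ball of radius $\varrho$ about $p$. By Whitney's extension theorem there is $\eta_0\in C^{1,1/2}$ whose 1-jet at each $p\in\Sigma$ is $\ell_p$.

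Now take a point at distance $r$ from $\Sigma$, with nearest point $p$, and consider the ball of radius $r/2$ about it. There $w-\re(z^{1/2}\ell_p)$ has root mean square $O(r^2)$, by \eqref{camp} and Hardy's inequality. Its Laplacian is $\dv F'+O(1)$, and the $C^{1/2}$ seminorm of $F'$ is $O(r^{1/2})$. By interior Schauder estimates, the single-valued function
\[
\eta_1=z^{-1/2}\big(w-\re(z^{1/2}\eta_0)\big)
\]
satisfies $|\eta_1|\leq Cr^{3/2}$, $|\nabla\eta_1|\leq Cr^{1/2}$ and $[\nabla\eta_1]_{1/2}\leq C$ on the concentric ball of radius $r/4$. Hence $\eta_1\in C^{1,1/2}$, and $w=\re(z^{1/2}(\eta_0+\eta_1))$. Together with the usual estimates away from $\Sigma$, this proves both assertions.
\end{proof}

By the injectivity just used, a section $w=\re(z^{1/2}\eta)\in\cS^1$ determines the 1-jet of $\eta$ along $\Sigma$. Put
\[
\mathfrak a(w)=\eta|_\Sigma\in C^{1,1/2},\qquad\mathfrak b(w)=\partial_z\eta|_\Sigma\in C^{1/2},\qquad\mathfrak c(w)=\partial_{\bar z}\eta|_\Sigma\in C^{1/2}.
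\]
Let $\cX_0\subset\cX$ be the closed subspace where $\mathfrak a=\mathfrak c=0$. For $w\in\cX_0$, the function
\[
\frac\eta z=\int_0^1\Big(\partial_z\eta+\frac{\bar z}z\,\partial_{\bar z}\eta\Big)(s,\tau z)\,d\tau
\]
is of class $C^{1/2}$, since $\partial_{\bar z}\eta$ vanishes on $\Sigma$. Therefore $\nabla:\cX_0\to\cS^0$ is bounded, and
\[
\nabla w=\tfrac32\re\big(\mathfrak b(w)z^{1/2}\nabla z\big)+O(r).
\]
In particular, $w\in\cX_0$ is nondegenerate exactly when $\mathfrak b(w)$ has no zeros.

We will perturb nondegenerate sections $u_0\in\cX_0$ such that, near $\Sigma$,
\begin{equation}\label{base}
\nabla u_0\in\cS^1,\qquad\Delta u_0=\re(z^{1/2}m)\quad\text{with $m$ smooth and }m|_\Sigma=0 .
\end{equation}
Any section $u_0$ that is harmonic and nondegenerate near $\Sigma$ meets all these local requirements. Indeed, $|\nabla^2u_0|\leq Cr^{-1/2}$, so Lemma~\ref{L.linear} applies to $u_0$ and to its cartesian derivatives. The bound $|u_0|\leq Cr^{3/2}$ gives $\mathfrak a=0$. The blow-up $\re(\mathfrak bz^{3/2}+\mathfrak cz^{1/2}\bar z)$ at a point of $\Sigma$ is harmonic, which gives $\mathfrak c=0$.

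To move the link, fix a small $r_0>0$ and a cutoff $\beta$ that equals $1$ near $0$ and is supported in $[0,1)$. For $v=(v_0,v_1)\in C^{1,1/2}(\Sigma,\C)\times C^{1/2}(\Sigma,\C)$, put
\[
\tilde v(s,z)=\beta(r/r_0)\big(v_0(s)+\bar z\,v_1^{(r)}(s)\big),\qquad\Phi_v(s,z)=(s,z+\tilde v(s,z)).
\]
Here $v_1^{(r)}$ is the convolution of $v_1$ with a mollifier of width $r$. Its derivatives of order $i\geq1$ are $O(r^{1/2-i})$, so $v\mapsto\tilde v$ is bounded into $C^{1,1/2}$. For small $v$, the map $\Phi_v$ extends by the identity to a $C^{1,1/2}$ diffeomorphism of $\R^3$. We pull operators back by the rule
\[
(\Phi^*\cL)(u\circ\Phi)=\det D\Phi\,(\cL u)\circ\Phi .
\]
This preserves divergence form. The new coefficients are
\[
\det D\Phi\,(D\Phi)^{-1}(\mathsf A\circ\Phi)(D\Phi)^{-T}\qquad\text{and}\qquad\det D\Phi\,(V\circ\Phi).
\]

\begin{lemma}\label{L.ift}
Let $u_0\in\cX_0$ be nondegenerate and satisfy \eqref{base}, and let $r_0$ be small enough. For $(\cL,g)$ near $(\Delta,\Delta u_0)$ in $\mathcal O\times\cY$, the equation
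\begin{equation}\label{pulled}
(\Phi_v^*\cL)w=g
\end{equation}
has a unique solution $(v,w)$ near $(0,u_0)$ with $w\in\cX_0$. The solution is a $C^1$ function of $(\cL,g)$, and $w\circ\Phi_v^{-1}$ is nondegenerate. If $\cL$ has smooth coefficients, and $g$ is smooth in $\{r\leq2r_0\}$ and vanishes near $\Sigma$, then the link $\Phi_v(\Sigma)$ is smooth.
\end{lemma}

\begin{proof}
The coefficients of $\Phi_v^*\cL$, as elements of $C^{1/2}$, are $C^1$ functions of $(v,\cL)$. Since $\nabla\cX_0\subset\cS^0$, the left side of \eqref{pulled} is a $C^1$ map into $\cY$. Its derivative in $(v,w)$ at $(0,u_0)$, with $\cL=\Delta$, is
\begin{equation}\label{lin}
(v,w)\longmapsto\Delta(w-Z_vu_0)+\dv(Z_v\,\Delta u_0).
\end{equation}
Here $Z_v$ is the real vector field with $ds(Z_v)=0$ and $dz(Z_v)=\tilde v$.

By \eqref{base}, $du_0=\re(z^{1/2}\omega)$ for a complex 1-form $\omega\in C^{1,1/2}$, which equals $\frac32\mathfrak b\,dz$ at points of $\Sigma$. In particular $\mathfrak b=\mathfrak b(u_0)$ lies in $C^{1,1/2}$. Thus $Z_vu_0\in\cX$, and
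\[
\mathfrak a(Z_vu_0)=\tfrac32\mathfrak b\,v_0,\qquad\mathfrak c(Z_vu_0)=\tfrac32\mathfrak b\,v_1+\lambda_1v_0+\lambda_2\bar v_0
\]
with fixed $\lambda_1,\lambda_2\in C^{1/2}$. This triangular system is invertible. Given $g\in\cY$, there is therefore exactly one $v$ for which $w=\Delta^{-1}g+Z_vu_0$ lies in $\cX_0$. By Lemma~\ref{L.linear}, $\|v\|\leq C\|g\|$ with $C$ independent of $r_0$. So the first term of \eqref{lin} is an isomorphism.

The second term is $\dv\re(z^{1/2}mZ_v)$. Since $m$ vanishes on $\Sigma$, its norm is at most $Cr_0^{1/2}\|v\|$. Hence \eqref{lin} is an isomorphism for small $r_0$, and the implicit function theorem applies. Nondegeneracy persists because $\mathfrak b(w)$ is uniformly close to $\mathfrak b(u_0)$.

For smoothness we use the parameter trick of S.~Angenent \cite{A}. Let $\Psi_\tau(s,z)=(s+\tau\beta_1(r),z)$, where $\beta_1=1$ on $[0,r_0]$ and $\beta_1$ is supported in $[0,2r_0)$. Then $\Psi_\tau^{-1}\Phi_v\Psi_\tau=\Phi_{v(\cdot+\tau)}$. So $(v(\cdot+\tau),w\circ\Psi_\tau)$ solves \eqref{pulled} with the data
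\[
\big(\Psi_\tau^*\cL,\ \det D\Psi_\tau\,(g\circ\Psi_\tau)\big).
\]
Under the stated hypotheses, the equation with these data is $C^\infty$ in $(\tau,v,w)$. Since $\nabla u_0\in\cS^1$ in the tube, we have $\|w\circ\Psi_\tau-u_0\|\leq C(\|w-u_0\|+|\tau|)$. After shrinking the neighborhood of the data once, the translated solution therefore stays in the region of uniqueness for small $\tau$. It follows that $\tau\mapsto v_0(\cdot+\tau)\in C^{1,1/2}$ is smooth. Hence $v_0$ is smooth, and so is $\Phi_v(\Sigma)=\{z=v_0(s)\}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P.resp}]
Fix a smooth function $\chi$ that vanishes near $\overline B_1$ and equals $1$ near the complement of $B_2$. Apply Lemma~\ref{L.ift} to $u_0=U-\chi P$, with the tube inside $B_1$. We have $\Delta u_0=-[\Delta,\chi]P$. For $(f,\cL)$ near $(P,\Delta)$, solve \eqref{pulled} with $g=-[\cL,\chi]f$, and put
\[
u=w\circ\Phi_v^{-1}+\chi f,\qquad\cQ(f,\cL)=-[\cL,\chi](w+\chi f).
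\]
The commutator has order one and is supported in the annulus, where $\Phi_v$ is the identity. So $\cQ$ is a $C^1$ map, and $\cQ=-[\cL,\chi]u$.

If $\cL f=0$ in $B_3$, then $\cL u=0$ there, away from the smooth link $\Sigma'=\Phi_v(\Sigma)$. The single-valued function $\chi u-f$ equals $w$ on $B_3\setminus B_2$, so it extends by $w$ to a decaying function on $\R^3$. It satisfies $-\cL(\chi u-f)=\cQ$, and hence equals $G_\cL\cQ$. This proves (1) and (2).

For (3), differentiate along $f=P+\tau$. By \eqref{lin}, $H=\dot w-Z_{\dot v}u_0+\chi$ is a harmonic section of finite energy that tends to $1$ at infinity. Moreover $\dot\cQ=-\Delta(\chi H)$. Therefore
\[
\int\dot\cQ=-\lim_{R\to\infty}\int_{\partial B_R}\partial_{|X|}H=-\int|\nabla H|^2 .
\]
This is negative, because $\cI_\Sigma$ has no nonzero parallel section.
\end{proof}

\section{Links in euclidean space: proof of Theorem~\ref{T.euclid}}\label{S.euclid}

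We begin with a local solution. Place the link $\Sigma$ in $B_1$, and let $u_0$ be a cutoff of
\[
\re\Big(z^{3/2}\big(1-\tfrac16m_{3/2}(s,0)\,\bar z\big)\Big).
\]
It is nondegenerate, and it satisfies \eqref{base} by \eqref{lapz}. Since $\Delta u_0=O(r^{3/2})$, we can approximate $\Delta u_0$ uniformly by smooth sections $g$ that vanish near $\Sigma$. Lemma~\ref{L.ift}, with $\cL=\Delta$, then gives a smooth link $\Sigma_1$ isotopic to $\Sigma$, and a nondegenerate section $u_1$ that is harmonic near $\Sigma_1$. Fix a closed tube $\mathcal N\subset B_1$ about $\Sigma_1$ such that $u_1$ is harmonic on a neighborhood of $\mathcal N$.

Next we approximate $u_1$ by global solutions. For a harmonic polynomial $P$, the section
\[
U_P=\chi P-\Delta^{-1}[\Delta,\chi]P
\]
of $\cI_{\Sigma_1}$ is harmonic and locally $H^1$, and $U_P-P\to0$ at infinity. These sections are due to W.~Sun; see \cite[Section 3]{HMT}. In general they do not satisfy \eqref{nondeg}. We claim that $u_1$ lies in their closure in $L^2(\mathcal N)$.

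Let $f\in L^2(\mathcal N)$ be orthogonal to all the $U_P$, and let $\varphi$ be the decaying solution of $-\Delta\varphi=f$ of finite energy. Green's formula gives
\[
0=\int fU_P=\lim_{R\to\infty}\int_{\partial B_R}\big(\varphi\,\partial_{|X|}P-P\,\partial_{|X|}\varphi\big)
\]
for every $P$. So every coefficient in the expansion of $\varphi$ in spherical harmonics vanishes, and $\varphi=0$ outside $B_1$. The complement of $\mathcal N$ is connected, and $\varphi$ is analytic there, so $\varphi=0$ outside $\mathcal N$. Hence $\int fu_1=\int\nabla\varphi\cdot\nabla u_1=0$, which proves the claim.

Finally we correct the branching set. Let $\beta_2$ be a cutoff that equals $1$ near $\Sigma_1$ and is supported in the interior of $\mathcal N$. Apply Lemma~\ref{L.ift} to the section $\beta_2u_1$, with a tube on which $\beta_2=1$. By the claim and interior estimates, we can choose $P$ so that $g=[\Delta,\beta_2]U_P$ is as close as we wish to $\Delta(\beta_2u_1)$ in $L^\infty$. Let $(v,w)$ be the corresponding solution of \eqref{pulled}, with $\cL=\Delta$. Since $\Phi_v$ is the identity on the support of $1-\beta_2$, the section
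\[
U=w\circ\Phi_v^{-1}+(1-\beta_2)U_P
\]
is well defined and harmonic on the complement of the smooth link $\Phi_v(\Sigma_1)$. It is nondegenerate, and $U-P\to0$ at infinity. This proves Theorem~\ref{T.euclid}.

\section{Concluding remarks: the whole link}\label{S.final}

Theorem~\ref{T.main} determines which knots are components, and which links are sublinks, of links of singularity models: all of them. It does not determine which links occur as the \emph{whole} link. The extra components have two separate origins. The reflected copies come from the symmetry, which keeps the number of propagating modes finite. The unknots supply the definite form in Step~3 of Section~\ref{S.loc}. We do not know whether either family can be omitted.

The construction is also specific to $\R^4$. It uses that the quotient of $\Sp^3$ by a maximal torus of rotations is an interval, so that the fundamental domains converge to a cylinder with compact cross-section. For spheres of higher dimension the quotient has dimension at least two, and the limit problem has infinitely many propagating modes.

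\end{document}
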